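\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\OO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ga}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\ov}{\overline}
\newcommand{\sub}{\subset}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Aut}{\operatorname{Aut}}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Bounding the moduli of nef curves on rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that smooth curves of genus $g\ge 20$ with non-negative self-intersection on rational surfaces
depend on at most $2g+7$ moduli. Both the bound and the range are optimal. A general curve of genus $g$ has such an
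embedding exactly when $g\le 12$. In particular, for $g\ge 13$ it does not move in a linear system on a rational surface.
We deduce the bound $2g+15$ for curves moving in non-trivial pencils on surfaces that are not of general type.
\end{abstract}

\maketitle

\section*{Introduction}

Severi \cite{Sev} proved that $M_g$ is unirational for $g\le 10$ by moving a general curve in a linear system of plane curves
with assigned nodes. B.~Segre \cite{Seg2} studied whether a general curve of higher genus can move in a linear system
on a rational surface, and obtained negative results under additional hypotheses on the system (see the survey \cite{Verra}).
For $g\ge 22$ the answer is negative because $M_g$ is not uniruled \cite{HM,EH,FJP}. This argument is not available
for $g\le 16$, where $M_g$ is uniruled (see \cite{Verra,FV}).

The quantitative form of the problem asks how many moduli the curves moving in linear systems can have.
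For a {\it fixed} surface and $g\ge 22$, Castorena and Ciliberto \cite{CC} showed that the answer is $2g+1$.
When the surface is allowed to vary, one is asking for the maximal dimension of a uniruled subvariety of $M_g$.
This question is raised in \cite{CC}, where it is attributed to Schreyer. The pentagonal locus, of dimension $2g+5$, is unirational
\cite{AC2}, while Farkas \cite[Cor.\ 1.4]{Far} recently obtained the upper bound $3g-4-\lfloor (g-1)/1250\rfloor$ for $g\ge 1250$.
As far as we know, no bound of the form $2g+O(1)$ was available even for varying rational surfaces.

In this paper we prove such a bound. It only requires the curve to have non-negative self-intersection, and in this generality it is sharp.

\bigskip

\noindent
{\bf Theorem A}. {\it Let $Z\sub M_g$ be an irreducible subvariety, and let $C$ be a very general point of $Z$.
Assume that $C$ can be embedded in a rational surface so that $C^2\ge 0$. Then $\dim Z\le 2g+9$, and
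$$\dim Z\le 2g+7 \quad\text{if } g\ge 20.$$
For every $g\ge 20$ equality holds for the locus of hexagonal curves.
A general curve of genus $g$ admits an embedding as above if and only if $g\le 12$.}

\medskip

The values $2g+9$ and $2g+8$ are attained for $g=15$ and $g=19$, respectively (see Sec.\ \ref{ex-sec}).
No assumption is made on the position of the base points, on their multiplicities, or on the regularity of the linear system.
Thus, Theorem A answers Segre's question in the negative for all $g\ge 13$. It does not decide the genera $11$ and $12$
(see Remark \ref{open-rem}).

We also consider irrational surfaces. For these, the case $Z=M_g$ was studied by Sernesi \cite{Ser2}.

\bigskip

\noindent
{\bf Theorem B}. {\it Let $Z\sub M_g$ be an irreducible subvariety, and let $C$ be a very general point of $Z$.
Assume that $C$ lies on a surface $S$, not birational to $C\times\P^1$, and that $h^0(\OO_S(C))\ge 2$.

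\noindent
(i) If $S$ is not of general type then $\dim Z\le 2g+15$.

\noindent
(ii) If $S$ is of general type then $\dim Z\le g+37\chi(\OO_S)+108$.}

\medskip

Trigonal curves on scrolls have $2g+1$ moduli, so the coefficient of $g$ in (i) is optimal.
Theorem B reduces the bound $2g+15$ for uniruled subvarieties of $M_g$ to the case of fibrations on surfaces of general type with
$\chi(\OO_S)\ge (g-92)/37$. We do not settle that case.

The two tools in the proof of Theorem A are classical. One is the count of parameters for curves of given geometric genus,
in the form given by Arbarello and Cornalba \cite{AC1}. The other is the adjunction process of Castelnuovo and Enriques,
which we run as a minimal model program with scaling. The new point is the choice of the surface on which to count.
On the original surface the count charges two parameters for every base point. On a minimal model it ignores the conditions imposed
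by the multiple points. We stop the adjunction process at the moment when the canonical class has degree at most $6$ on the curve.
There the normal bundle has index of speciality at most one, and the Picard number is controlled by the nefness of an adjoint divisor.

\medskip

\noindent
{\it Conventions}. We work over $\C$ and assume that $g\ge 2$. Surfaces are smooth, connected and projective.
The letter $C$ always denotes a smooth connected projective curve of genus $g$. By a {\it model} of $C$ on a surface $X$
we mean a morphism $\nu:C\to X$ that is birational onto its image.

\section{Curves on rational surfaces}

\subsection{Numbers of moduli}\label{mu-sec}

For a smooth projective variety $X$, let $\mu(X)$ be the smallest transcendence degree over $\Q$ of an algebraically closed
subfield of $\C$ over which $X$ can be defined. For a curve, $\mu(C)$ is the dimension of the smallest closed subvariety of $M_g$
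that is defined over $\ov{\Q}$ and contains $[C]$. There are only countably many such subvarieties, so a very general point $C$
of an irreducible subvariety $Z$ satisfies
$$\mu(C)\ge\dim Z.$$
Hence, it suffices to prove the upper bounds of Theorems A and B for $\mu(C)$.

We will use two consequences of the Riemann--Hurwitz formula and the Riemann existence theorem:
\begin{align}
&\mu(C)\le 2g+2k-5 &&\text{if $C$ has a map of degree $k$ to $\P^1$},\label{gon-eq}\\
&\mu(C)\le 2g-2 &&\text{if $C$ has a map of degree $\ge 2$ to an irrational curve}.\label{cover-eq}
\end{align}

\begin{lem}\label{kur-lem}
For a surface $X$ with the Kuranishi space $\Def(X)$ one has
$$\mu(X)\le\dim\Def(X)\le h^1(T_X).$$
\end{lem}

\begin{proof}
Write $X$ as the fibre over a complex point $t$ of a smooth projective family defined over $\ov{\Q}$, with smooth irreducible base $T$.
Choose \'etale coordinates on $T$ near $t$, defined over $\ov{\Q}$.
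The fibre of the classifying map $(T,t)\to\Def(X)$ over the base point has a component $T'$ of dimension
$q\ge\dim T-\dim\Def(X)$. All members of the family over $T'$ are isomorphic to $X$.
Some $q$ of our coordinates restrict to local coordinates at a smooth point of $T'$, so there is a point $t'\in T'$ at which
they take algebraic values. The fibre over $t'$ is defined over a field of transcendence degree at most $\dim T-q$.
\end{proof}

\subsection{Counting parameters on a model}

We need the following result of Arbarello and Cornalba (see \cite{AC1} and \cite[Sec.\ 3.B]{HMo}).
Let $V$ be an irreducible subvariety of the Hilbert scheme of a surface $X$. Suppose that its general point is an integral curve
with the normalization $\nu:C\to X$. Then the tangent space to $V$ at this point injects into $H^0(N_\nu/\text{torsion})$,
where $N_\nu$ is the normal sheaf of $\nu$. Since $N_\nu/\text{torsion}$ is a subsheaf of $\om_C\otimes\nu^*\om_X^{-1}$, we get
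\begin{equation}\label{AC-eq}
\dim V\le h^0(\om_C\otimes\nu^*\om_X^{-1}).
\end{equation}

\begin{lem}\label{count-lem}
Let $\nu:C\to X$ be a model.

\noindent
(i) One has $\mu(C)\le\mu(X)+h^0(\om_C\otimes\nu^*\om_X^{-1})$.

\noindent
(ii) If $X$ is rational and $C$ is not hyperelliptic then
$$\mu(C)\le 10-2K_X^2+h^0(\om_C\otimes\nu^*\om_X^{-1}).$$
\end{lem}

\begin{proof}
(i) Let $k\sub\C$ be an algebraically closed field of definition of $X$ of transcendence degree $\mu(X)$.
Let $V$ be the closure over $k$ of the point $\Ga=\nu(C)$ in the Hilbert scheme of $X$.
A very general complex point of $V$ is conjugate to $\Ga$ under $\Aut(\C/k)$. So it is an integral curve of geometric genus $g$
with the same value of $h^0(\om_C\otimes\nu^*\om_X^{-1})$, and its normalization is hyperelliptic only if $C$ is.
The image of the moduli map $V\dashrightarrow M_g$ is defined over $k$ and has $[C]$ in its closure.
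Hence, this image has dimension at least $\mu(C)-\mu(X)$. It remains to apply \eqref{AC-eq}.

\noindent
(ii) First we check that $\Ga$ has finite stabilizer in $\Aut^0(X)$. A connected group preserving $\Ga$ acts trivially on it, since $g\ge 2$.
So otherwise there would be a nonzero vector field on $X$ vanishing along $\Ga$.
Let $F$ be a general line if $X=\P^2$, and a general fibre of a ruling $X\to\P^1$ otherwise.
Then $T_X|_F$ is a sum of line bundles of degree $\le 2$, so $\Ga\cdot F\le 2$. This is impossible for a non-hyperelliptic curve of genus $\ge 2$.
The same argument applies to a very general point of $V$.

Now let $W$ be the closure of $\Aut^0(X)\cdot V$. The general fibres of the moduli map of $W$ have dimension at least $h^0(T_X)$.
Applying \eqref{AC-eq} to $W$ and using Lemma \ref{kur-lem}, we obtain
$$\mu(C)\le h^1(T_X)-h^0(T_X)+h^0(\om_C\otimes\nu^*\om_X^{-1}).$$
For a rational surface we have $h^2(T_X)=h^0(\Omega^1_X\otimes\om_X)=0$ and $\chi(T_X)=2K_X^2-10$, which gives the assertion.
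\end{proof}

For a model $\nu:C\to X$ on a rational surface let us set
$$e(\nu)=2K_X^2+\deg\nu^*\om_X+g-1,\qquad h(\nu)=h^0(\nu^*\om_X).$$
By Riemann--Roch, Lemma \ref{count-lem}(ii) can be rewritten as
\begin{equation}\label{main-eq}
\mu(C)\le 2g+8-e(\nu)+h(\nu).
\end{equation}
For a plane model of degree $d$ this says that $\mu(C)\le g+3d-9$.

\subsection{The adjunction process}\label{adj-sec}

Let $S$ be a rational surface, and let $C\sub S$ be a curve with $C^2\ge 0$. We construct a sequence of blow-downs
$$S=S_0\to S_1\to\cdots\to S_N.$$
We denote by $\nu_i:C\to S_i$ the induced model, by $\Ga_i$ its image, and by $K_i$ the canonical class of $S_i$.

Suppose that $S_i$ has been constructed. The curve $\Ga_i$ is irreducible and $\Ga_i^2\ge 0$, so it is nef.
By the cone theorem (see \cite[Sec.\ 1.3]{KM}), the closed cone of curves of $S_i$ is generated by its part on which $K_i\ge 0$ and by the
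$K_i$-negative extremal curves $E$. Such a curve is a $(-1)$-curve, a fibre of a $\P^1$-bundle structure on $S_i$, or a line on $S_i=\P^2$.
The ratios $(\Ga_i\cdot E)/(-K_i\cdot E)$ lie in $\frac16\Z_{\ge 0}$, so they have a minimum $t_i$.
For $t\ge 0$ the divisor $\Ga_i+tK_i$ is nef exactly when $t\le t_i$.

If the minimum is attained on a $(-1)$-curve $E$, we define $S_{i+1}$ by contracting $E$, and set $m_{i+1}=\Ga_i\cdot E=t_i$.
Then $\Ga_i+t_iK_i$ is the pull-back of $\Ga_{i+1}+t_iK_{i+1}$, so $t_{i+1}\ge t_i$. In particular,
$$0\le m_1\le m_2\le\cdots\le m_N.$$
Otherwise we stop and set $N=i$. There are two possibilities for the last surface:
\begin{itemize}
\item $S_N=\P^2$ and $t_N=d/3$, where $d=\deg\Ga_N$;
\item $S_N$ is a Hirzebruch surface and $t_N=k/2$, where $k$ is the degree of $\Ga_N$ on the fibres of a ruling.
\end{itemize}
In both cases $K_N\cdot\Ga_N<0$. Indeed, on a Hirzebruch surface $-K_N$ is a positive combination of a fibre and the minimal section.

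Let us set
$$u_i=K_i^2,\quad v_i=K_i\cdot\Ga_i,\quad n_i=\Ga_i^2,\quad e_i=e(\nu_i)=2u_i+v_i+g-1,\quad h_i=h(\nu_i).$$
We have $n_0+v_0=2g-2$, and
\begin{equation}\label{step-eq}
u_i=u_{i-1}+1,\qquad v_i=v_{i-1}-m_i,\qquad n_i=n_{i-1}+m_i^2.
\end{equation}

\begin{lem}\label{e-lem}
Let $m\ge 1$ be an integer such that $m_j\le m$ for all $j\le i$. Then
$$2m\,e_i\ge 4m\,u_i+3m\,v_i+n_i.$$
If equality holds then $m_j\in\{0,m\}$ for all $j\le i$, and $(m-1)n_0=0$.
\end{lem}

\begin{proof}
By \eqref{step-eq}, the difference of the two sides is
$$m(2g-2-v_i)-n_i=(m-1)n_0+\sum_{j\le i}m_j(m-m_j),$$
and $n_0=C^2\ge 0$.
\end{proof}

\begin{lem}\label{three-lem}
Assume that $t_N>3$ and $t_i\ge 3$. Then $n_i+7v_i+12u_i\ge -2$.
\end{lem}

\begin{proof}
Set $P_i=\Ga_i+3K_i$. The expression in question is $P_i\cdot(P_i+K_i)$.
Let $j\ge i$ be the first index with $t_j>3$. All contractions between $S_i$ and $S_j$ have multiplicity $3$,
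so $P_i$ is the pull-back of $P_j$, and $P_i\cdot(P_i+K_i)=P_j\cdot(P_j+K_j)$.

If $P_j^2>0$ then $P_j$ is nef and big. By the Kawamata--Viehweg vanishing theorem,
$$0\le h^0(K_j+P_j)=1+\tfrac12P_j\cdot(P_j+K_j).$$
If $P_j^2=0$, we use that $P_j+\epsilon K_j$ is nef for small $\epsilon>0$. Intersecting it with $P_j$ gives $P_j\cdot K_j\ge 0$.
\end{proof}

\subsection{The upper bounds in Theorem A}

By Sec.\ \ref{mu-sec}, both upper bounds are consequences of the following statement.

\begin{prop}\label{main-prop}
Let $C$ be a curve on a rational surface with $C^2\ge 0$. If $\mu(C)\ge 2g+8$ then $g\le 19$ and $\mu(C)\le 2g+9$.
\end{prop}

\begin{proof}
Since $\mu(C)\le 3g-3$, we have $g\ge 11$. By \eqref{gon-eq}, the gonality of $C$ is at least $7$.
By \eqref{main-eq},
\begin{equation}\label{eh-eq}
e(\nu)\le h(\nu)\quad\text{for every model $\nu$ of $C$ on a rational surface.}
\end{equation}
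For a plane model of degree $d$ this gives $3d\ge g+17$. Thus, every plane model of $C$ has degree at least $10$.

We run the process of Sec.\ \ref{adj-sec}. By what we have just seen, $t_N>3$ for both types of $S_N$.
Let $a$ be the first index with $t_a\ge 3$, so that $m_j\le 2$ for $j\le a$.
Let $i$ be the first index such that $i\ge a$ and $v_i\le 6$. It exists because $v_N<0$.
We write $u,v,n,e,h$ for $u_i,v_i,n_i,e_i,h_i$.

Since $C$ has no pencils of degree $\le 6$, we have $h\le 1$. Also, $h=0$ if $v<0$. Hence, by \eqref{eh-eq},
\begin{equation}\label{e1-eq}
e\le 1,\qquad\text{and}\qquad e\le 0\ \text{ if } v<0.
\end{equation}
By Lemma \ref{three-lem},
\begin{equation}\label{P-eq}
n+7v+12u\ge -2.
\end{equation}
If $i>a$ then $m_i\ge 3$ and $v+m_i=v_{i-1}\ge 7$. We distinguish three cases.

\medskip

\noindent
{\bf Case I: $i=a$}. Lemma \ref{e-lem} with $m=2$ and \eqref{P-eq} give
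\begin{equation}\label{4e-eq}
4e\ge 8u+6v+n\ge -4u-v-2.
\end{equation}
Adding the equality $e=2u+v+g-1$, we get
\begin{equation}\label{5e-eq}
5e\ge g-3-2u.
\end{equation}
If $v\ge 0$ then $e\le 1$ implies that $2u\le 2-g$. Then \eqref{5e-eq} gives $5e\ge 2g-5\ge 17$, a contradiction.
Therefore, $v<0$, $h=0$ and $e\le 0$.

Since $u\le 9$, we have $5e\ge g-21$. For $g\ge 12$ this gives $e\ge -1$, so $\mu(C)\le 2g+9$ by \eqref{main-eq}.
For $g=11$ this bound is trivial.

Suppose that $g\ge 20$. Then \eqref{5e-eq} gives $0\ge 5e\ge 17-2u$, which forces $u=9$ and $e=0$.
So $S_i=\P^2$ and $v=-3d$, where $d=\deg\Ga_i$. Now \eqref{4e-eq} gives $3d\le 38$, i.e., $d\le 12$,
while $e=0$ means that $g=3d-17\le 19$. This contradiction proves the Proposition in Case I.

\medskip

We will show that the other two cases do not occur.

\medskip

\noindent
{\bf Case II: $i>a$ and $m:=m_i\ge 4$}. If $u\ge 0$, we apply Lemma \ref{count-lem}(ii) to $\nu_{i-1}$.
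We have $u_{i-1}\ge -1$, and the line bundle $\om_C\otimes\nu_{i-1}^*\om_{S_{i-1}}^{-1}$ has degree less than $2g-2$.
Hence, $\mu(C)\le g+12<2g+8$, a contradiction.

So $u\le -1$. The divisor $\Ga_i+mK_i$ is nef, which gives $n+2mv+m^2u\ge 0$.
Combining this with Lemma \ref{e-lem}, we obtain
$$2e\ge 4u+3v+\frac nm\ge v-(m-4)u\ge(7-m)+(m-4)=3.$$
This contradicts \eqref{e1-eq}.

\medskip

\noindent
{\bf Case III: $i>a$ and $m_i=3$}. Here $v\ge 4$. By Lemma \ref{e-lem} with $m=3$ and by \eqref{P-eq},
$$6\ge 6e\ge 12u+9v+n\ge 2v-2\ge 6.$$
Thus, $v=4$, $e=h=1$, and equality holds in Lemma \ref{e-lem}. So $n_0=0$ and $m_j\in\{0,3\}$ for all $j\le i$.
It follows that $2g-6=\sum_{j\le i}m_j$ is divisible by $3$. Hence, $g\ge 12$, $i\ge 2$ and $m_{i-1}=3$.

Let $E\sub S_{i-1}$ and $E'\sub S_{i-2}$ be the last two contracted curves. Set $D=\nu_{i-1}^*E$ and $D'=\nu_{i-2}^*E'$.
These are effective divisors of degree $3$ on $C$. Since $h=1$, we have $\nu_i^*\om_{S_i}\simeq\OO_C(R)$ for an effective divisor $R$ of degree $4$.
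By \eqref{step-eq}, $e_{i-1}=2$ and $e_{i-2}=3$, so \eqref{eh-eq} gives
$$h^0(R+D)\ge 2,\qquad h^0(R+D+D')\ge 3.$$
As the gonality is at least $7$, the series $|R+D|$ is a base point free pencil of degree $7$.
Let $x$ be a rational function with the polar divisor $R+D$. We now choose a function
$$y\in H^0(R+D+D')\setminus H^0(R+D),$$
according to the position of the image $p\in S_{i-1}$ of $E'$.

\smallskip

\noindent
(a) Suppose that $p\notin E$. Then $D$ and $D'$ are disjoint. The blow-up of $S_i$ at the image of $p$ carries a model of $C$ with $e=2$,
so \eqref{eh-eq} gives $h^0(R+D')\ge 2$. This pencil is again base point free, and we take $y$ with the polar divisor $R+D'$.

\smallskip

\noindent
(b) Suppose that $p\in E$. The strict transform of $E$ in $S_{i-2}$ has intersection number $3-3=0$ with $\Ga_{i-2}$, so it is disjoint from $\Ga_{i-2}$.
Hence, $D=D'$. In this case we choose $y$ arbitrarily.

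\smallskip

We claim that $\phi=(1:x:y):C\to\P^2$ is a model. Since $x$ has prime degree, the only alternative is that $y\in\C(x)$.
As $\deg y\le 10$, the polar divisor of $y$ would then be a single fibre of $x$, contained in $R+D+D'$.
Since $\deg D'<7$, this fibre would meet $R+D$, and so would coincide with $R+D$. This contradicts the choice of $y$.

Plane models of $C$ have degree at least $10$. Therefore, the net $\langle 1,x,y\rangle\sub H^0(R+D+D')$ has no base points, and $\phi(C)$ has degree $10$.
By the bound on the gonality, all points of $\phi(C)$ have multiplicity at most $3$, and so do all infinitely near points.

In case (a), the functions $x/y$ and $1/y$ both vanish on the divisor $D'$, so $(0:0:1)$ is a triple point of $\phi(C)$.
By symmetry, so is $(0:1:0)$.

In case (b), the absence of base points means that at each point of $D$ the pole of $y$ has the full order allowed by $R+2D$.
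So near the support of $D$ the divisors of $x/y$ and $1/y$ are $D$ and $R+2D$, and $(0:0:1)$ is a triple point.
On its blow-up we have the coordinates $x/y$ and $1/x$, whose divisors near the support of $D$ are $D$ and $R+D$.
Thus, there is a second, infinitely near, triple point.

In both cases we blow up the two triple points. This gives a model $\nu$ on a rational surface $X$ with $K_X^2=7$ and $\deg\nu^*\om_X=-30+6=-24$.
Then $h(\nu)=0$ and $e(\nu)=g-11\ge 1$, which contradicts \eqref{eh-eq}.
\end{proof}

\section{Examples and irrational surfaces}

\subsection{End of the proof of Theorem A}\label{ex-sec}

Let $\Ga$ be an integral curve on a surface, and let $\delta$ be the difference between its arithmetic and geometric genus.
We resolve $\Ga$ by blowing up singular points, of multiplicities $m_j\ge 2$.
Then $\sum m_j(m_j-1)=2\delta$ and $m_j^2\le 2m_j(m_j-1)$, so the strict transform $C$ satisfies
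\begin{equation}\label{res-eq}
C^2=\Ga^2-\sum m_j^2\ge\Ga^2-4\delta.
\end{equation}

\medskip

\noindent
{\it Hexagonal curves}. Let $g\ge 20$. The hexagonal locus is irreducible of dimension $2g+7$.
By a theorem of Segre \cite{Seg1} (see also \cite{AC2}), its general member has a plane model of degree $d=\lceil g/2\rceil+4$
with a point of multiplicity $d-6$. After blowing up this point we have $\Ga^2=12d-36$ and $\delta=5d-20-g$. By \eqref{res-eq},
$$C^2\ge 4g-8d+44\ge 8.$$
So the bound $2g+7$ is attained.

\medskip

\noindent
{\it General curves}. By Brill--Noether theory, a general curve of genus $g$ has a plane model of degree $d=g+2-\lfloor g/3\rfloor$.
Then \eqref{res-eq} gives $C^2\ge 4g-d^2+6d-4$. For $g=2,3,\ldots,12$ the right-hand side equals
$$12,\ 16,\ 17,\ 16,\ 20,\ 17,\ 12,\ 16,\ 9,\ 0,\ 4.$$
So the required embedding exists for $g\le 12$.

For $g\ge 13$ we have $3g-3>2g+9$, so by Proposition \ref{main-prop} it does not exist for a very general curve.
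The curves admitting such an embedding form a countable union of constructible subsets of $M_g$, so each of these subsets has dimension at most $2g+9$.
This finishes the proof of Theorem A.
\qed

\begin{rem}
By \cite{Ser1}, for $d\ge 5$ and $d-2\le g\le\binom{d-1}{2}$ there is a family of irreducible nodal plane curves of degree $d$ and genus $g$
with $\min(3g-3,\,g+3d-9)$ moduli. Curves of degree $11$ with $30$ nodes have $g=15$, $C^2=1$ and $39=2g+9$ moduli.
Curves of degree $12$ with $36$ nodes have $g=19$, $C^2=0$ and $46=2g+8$ moduli.
Thus, neither the bound $2g+9$ nor the condition $g\ge 20$ in Theorem A can be improved.
\end{rem}

\subsection{Proof of Theorem B}

The assumption $h^0(\OO_S(C))\ge 2$ implies that $C^2\ge 0$. If $S$ is rational, we apply Theorem A.
If $S$ is birationally ruled over an irrational curve $Y$, then $C$ dominates $Y$. The degree of $C\to Y$ is at least $2$,
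since $S$ is not birational to $C\times\P^1$. So \eqref{cover-eq} applies.

From now on we assume that $S$ has non-negative Kodaira dimension. Let $X$ be its minimal model, and let $\nu:C\to X$ be the induced model of $C$.
Set $\chi=\chi(\OO_X)$ and $v=\deg\nu^*\om_X$. Since $K_X$ is nef and $C^2\ge 0$, we have
$$0\le v\le K_S\cdot C\le 2g-2.$$
Hence, Lemma \ref{count-lem}(i) and Clifford's theorem give
\begin{equation}\label{cliff-eq}
\mu(C)\le\mu(X)+g-\frac v2.
\end{equation}

If $X$ is of general type then $\dim\Def(X)\le 10\chi+3K_X^2+108$ by \cite[Thm.\ B]{Cat}, and $K_X^2\le 9\chi$ by the Bogomolov--Miyaoka--Yau inequality.
Together with Lemma \ref{kur-lem} and \eqref{cliff-eq}, this proves (ii).

To prove (i), we can assume that $g\ge 19$, since otherwise $3g-3\le 2g+15$.
If $X$ has Kodaira dimension $0$ then $h^1(T_X)\le 20$, and \eqref{cliff-eq} gives $\mu(C)\le g+20\le 2g+15$.

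It remains to treat Kodaira dimension $1$. Let $X\to Y$ be the elliptic fibration, and let $k\ge 1$ be the degree of $C\to Y$.
The linear system $|C|$ cuts out a pencil on a general fibre, so $k\ge 2$.
If $Y$ is irrational we use \eqref{cover-eq}. If $Y=\P^1$ and $k\le 10$ we use \eqref{gon-eq}.
So let $Y=\P^1$ and $k\ge 11$.

Let $l$ be the number of multiple fibres. We claim that
\begin{equation}\label{ell-eq}
\mu(X)\le 10\chi-2+l.
\end{equation}
For $\chi\ge 1$, the Jacobian fibration $J$ is given by a Weierstrass equation whose coefficients are binary forms of degrees $4\chi$ and $6\chi$.
So it depends on at most $10\chi-2$ parameters, and the positions of the multiple fibres add at most $l$ parameters.
For $\chi=0$, the fibration $J$ is a product and $l\ge 3$, so there are at most $1+(l-3)$ parameters in all.
Thus, $J$ and the positions of the multiple fibres are defined over an algebraically closed field $k_0$ of transcendence degree at most $10\chi-2+l$.

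Let $U\sub\P^1$ be the open set over which $X$ is smooth. Over $U$ the surface $X$ is a $J$-torsor. It has finite order $r$, because $X$ is projective.
So its class comes from the \'etale cohomology group $H^1(U,J[r])$. This group does not change under the extension of algebraically closed fields $k_0\sub\C$.
Hence, $X$ is defined over $k_0$, which proves \eqref{ell-eq}.

By the canonical bundle formula, $v\ge k(\chi-2+l/2)$. Therefore,
$$\mu(X)\le 18+10\Bigl(\chi-2+\frac l2\Bigr)\le 18+\frac{10}{11}v.$$
Substituting this into \eqref{cliff-eq} and using that $v\le 2g-2$ and $g\ge 19$, we get
$$\mu(C)\le g+18+\frac{9}{22}v\le 2g+17-\frac{2}{11}(g-1)<2g+15.$$
\qed

\begin{rem}
Let $Z\sub M_g$ be a uniruled subvariety with $\dim Z\ge 2g+16$. A very general point $C$ of $Z$ has no nontrivial automorphisms.
So a rational curve in $Z$ through $[C]$ comes from a non-isotrivial fibration $S\to\P^1$ having $C$ as a fibre.
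The surface $S$ is not birational to $C\times\P^1$: otherwise a general fibre would dominate $C$, and hence be isomorphic to it.
By Theorem B, $S$ is of general type and $\chi(\OO_S)\ge(g-92)/37$. This is the reduction mentioned in the Introduction.
\end{rem}

\begin{rem}\label{open-rem}
For $g=11$ and $g=12$ a general curve does lie on a rational surface with $C^2\ge 0$. So to decide whether it can move in a pencil on such a surface,
one has to use the existence of a second section of $\OO_S(C)$, which the proof of Theorem A does not do.
Any such pencil would belong to Case I of Proposition \ref{main-prop}.
\end{rem}

\end{document}
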